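\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{\bf Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\renewcommand{\H}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
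\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Twisted higher Green's functions and dilogarithms]{Higher Green's functions twisted by modular symbols and dilogarithms at CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dilogarithmic counterpart of the Gross--Zagier algebraicity conjecture. If the terms of a principal higher Green's function are weighted by the modular symbols of an elliptic curve, then its normalised CM values are rational combinations of elliptic dilogarithms of algebraic points. Weighting by Dedekind sums gives Bloch--Wigner dilogarithms of algebraic numbers. This holds for every level, every weight $2k\geq 4$ and every pair of CM points.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

A classical conjecture of Gross and Zagier \cite{GZ,GKZ} concerns the CM values of the higher Green's functions
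\[
G_k(z,w)\coloneqq\sum_{\gamma\in\Gamma/\{\pm1\}}g_k(z,\gamma w),\qquad g_k(z,w)\coloneqq-2Q_{k-1}\left(1+\frac{|z-w|^2}{2\im z\im w}\right),
\]
where $k\geq2$ is an integer, $\Gamma\coloneqq\Gamma_0(N)$, and $Q_{k-1}$ is the Legendre function of the second kind. Let $R_m$ be the set of integral matrices of determinant $m$ whose lower left entry is divisible by $N$. A \emph{relation} is a finitely supported family $\lambda=(\lambda_m)_{(m,N)=1}$ of rational numbers with $\sum_m\lambda_ma_m=0$ for every cusp form $\sum_m a_mq^m\in S_{2k}(\Gamma)$. Put
\[
G_{k,\lambda}(z,w)\coloneqq\sum_m\lambda_mm^{k-1}\sum_{x\in\Gamma\backslash R_m}G_k(z,xw).
\]
The conjecture, proved by Li \cite{Li} and by Bruinier, Li and Yang \cite{BLY}, says that
\begin{equation}\label{eq:GZ}
|d_1d_2|^{\frac{k-1}2}G_{k,\lambda}(z_1,z_2)\in\Q\cdot\log\big|\Qb^\times\big|
\end{equation}
for CM points $z_1,z_2$ of discriminants $d_1,d_2$, away from the singularities. Raising $G_k(\cdot,z_2)$ to weight $2k$ gives a meromorphic modular form with poles at CM points. The rationality theorems of Alfes-Neumann, Bringmann, L\"obrich, Males and Schwagenscheidt \cite{ABMS,ABS,LS} for the cycle integrals of these forms are a companion of \eqref{eq:GZ}.

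All of these results concern sums over $\Gamma$ with the trivial character. In this paper we show that the first derivative of $G_{k,\lambda}$ with respect to the character is still arithmetic, with dilogarithms in place of logarithms. Such derivatives are sums weighted by modular symbols. They go back to Goldfeld \cite{Gol} in the case of Eisenstein series, and their spectral theory was used by Petridis and Risager \cite{PR} to find the distribution of modular symbols. The weights are not defined by congruences, so the theta lifts behind \eqref{eq:GZ} and \cite{ABMS} do not apply to them.

Let $E$ be either $\Gm$ or an elliptic curve over $\Qb$. In the second case we fix any uniformisation $E(\C)=\C^\times/q_E^\Z$. Let $D(t)\coloneqq\im\operatorname{Li}_2(t)+\arg(1-t)\log|t|$ be the Bloch--Wigner function, and put
\[
D_{\Gm}(t)\coloneqq D(t),\qquad D_E(t)\coloneqq\sum_{i\in\Z}D\left(q_E^it\right)\quad\text{if $E$ is elliptic}.
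\]
The latter is Bloch's elliptic dilogarithm \cite{Bl}. Let $u\colon Y_0(N)\to E$ be a non-constant morphism over $\Qb$, that is, a modular unit or a modular parametrisation. Lift it to a holomorphic map $\H\to\C^\times$, and let $\theta\colon\H\to\R$ be a continuous branch of the argument of the lift. Then $\gamma\mapsto\theta(\gamma z)-\theta(z)$ is a homomorphism $\Gamma\to\R$ which does not depend on $z$. We define
\[
G_k^\theta(z,w)\coloneqq\sum_{\gamma\in\Gamma/\{\pm1\}}\big(\theta(\gamma w)-\theta(z)\big)\,g_k(z,\gamma w),
\]
where terms with $\gamma w=z$ are read as $0$. The series converges absolutely and is $\Gamma$-invariant in each variable. For two relations $\lambda$ and $\mu$ we set
\[
G^\theta_{k,\lambda,\mu}(z,w)\coloneqq\sum_{m,n}\lambda_m\mu_n(mn)^{k-1}\sum_{x\in\Gamma\backslash R_m}\ \sum_{x'\in\Gamma\backslash R_n}G^\theta_k(xz,x'w).
\]
Our main result is the following. It is deduced from a more general identity of differential forms, which is given in Theorem~\ref{thm:main}.

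\begin{theorem}\label{thm:intro}
Let $z_1,z_2$ be CM points of discriminants $d_1,d_2$. Then there are finitely many $r_j\in\Q$ and $P_j\in E(\Qb)$ such that
\[
|d_1d_2|^{\frac{k-1}2}\,G^\theta_{k,\lambda,\mu}(z_1,z_2)=\sum_jr_jD_E(P_j).
\]
\end{theorem}

There is no condition on $N$ or on the discriminants, and the CM fields may be equal or distinct. We know of no earlier result on the CM values of these functions for $k\geq2$. If $\lambda,\mu\neq0$, then $G^\theta_{k,\lambda,\mu}$ is not identically zero, since it fails to be real-analytic along the Hecke correspondence of largest degree which occurs. Our proof does not determine the points $P_j$ or their field of definition.

\begin{example}
Take $k=2$, so that $Q_1(t)=\frac t2\log\frac{t+1}{t-1}-1$. For $N=2$ there are no cusp forms of weight $4$, and the theorem applies to $G_2^\theta$ itself. For $u(\tau)=\Delta(2\tau)/\Delta(\tau)$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c>0$, the weights are given by Dedekind sums,
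\[
\theta(\gamma\tau)-\theta(\tau)=2\pi\left(\frac{a+d}c+12s(d,c)-12s\left(d,\tfrac c2\right)\right).
\]
Thus $\sqrt{d_1d_2}\,G_2^\theta(z_1,z_2)$ is a rational combination of values of $D$ at algebraic numbers.

For $N=11$ we may take $E=X_0(11)$. Then $\theta(\tau)=2\pi\re\big(\Omega^{-1}\int_{i\infty}^\tau\omega\big)$, where $\omega=\eta(\tau)^2\eta(11\tau)^2d\tau$ and $\Omega$ is a primitive period of $\omega$. Every form in $S_4(\Gamma_0(11))$ satisfies $a_3+4a_2-3a_1=0$. For this relation the theorem gives elliptic dilogarithms of algebraic points of $X_0(11)$.
\end{example}

The proof of Theorem~\ref{thm:intro} has three steps. Write $[f,g]\coloneqq f*dg-g*df$ for the Green's form of two functions on a Riemann surface, where $*dx=dy$. In the first step we obtain by unfolding that
\[
4\pi\,G^\theta_{k,\lambda,\mu}(z_1,z_2)=\int_{\Gamma\backslash\H}\big[G_{k,\lambda}(\cdot,z_1),G_{k,\mu}(\cdot,z_2)\big]\wedge d\theta .
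\]

In the second step we show that each of the two Green's functions is the regulator of a higher Chow cycle on the generic fibre of a Kuga--Sato variety (Theorem~\ref{thm:motivic}). This explanation of \eqref{eq:GZ} was proposed by Mellit \cite{Me}, and cases of weight four were treated in \cite{BF,DK,Me,Sr}. A recent preprint of Du \cite{Du} obtains closely related rational equivalences among Heegner cycles of all weights, by a different method. We need the statement for individual CM points at every level, and we give an independent proof. The cycles come from polynomial solutions of Weierstrass equations of K3 surfaces. This is inspired by the quasimap spaces of Gromov--Witten theory \cite{CKM,Gi} and by the relations of Marian, Oprea and Pandharipande \cite{MOP}. We obtain too few cycles directly, and we reach all relations by combining a dimension count with Borcherds' devices of duality and multiplication by theta functions \cite{Bo1,Bo2}.

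In the third step we take the cup product of the two cycles, which lies in $K_2$ of a function field. Writing it as a sum of symbols produces a biextension in the sense of Hain \cite{Ha}. We show that the height of this biextension is a primitive for the difference between the Green's form and the regulator form of the symbols. The symbols contribute dilogarithms by a formula of Bloch. If $E=\Gm$, then the height at the cusps also contributes, and we identify it with the period of a mixed Tate motive.

Section~\ref{sec:prelim} contains preliminaries, including the first step. In Section~\ref{sec:K3} we construct the cycles, and in Section~\ref{sec:relations} we show that they account for all relations. The biextension is studied in Section~\ref{sec:biext}. In Section~\ref{sec:main} we state the general result and prove Theorem~\ref{thm:intro}.

\section{Preliminaries}\label{sec:prelim}

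Throughout, $l\coloneqq k-1$, $y\coloneqq\im\tau$ and $q\coloneqq e^{2\pi i\tau}$. Chow groups and motives have rational coefficients.

\subsection{Green's forms}

\begin{lemma}\label{lem:unfold}
The series $G_k^\theta(z,w)$ converges absolutely, and
\[
4\pi\,G_k^\theta(z,w)=\int_{\Gamma\backslash\H}[G_k(\cdot,z),G_k(\cdot,w)]\wedge d\theta.
\]
\end{lemma}

\begin{proof}
The form $[g_k(\cdot,z),g_k(\cdot,w)]$ is closed away from $z$ and $w$, because both functions have the same Laplace eigenvalue. Since $d\theta=\im(f\,d\tau)$ with $f\in M_2(\Gamma)$, we have $\theta=O(e^R)$ on a hyperbolic circle of radius $R$. This circle has length $O(e^R)$, and the Green's form is $O(e^{-2kR})$ on it. As $g_k(\tau,z)\sim2\log|\tau-z|$ near $z$, Stokes' Theorem gives
\[
\int_\H[g_k(\cdot,z),g_k(\cdot,w)]\wedge d\theta=4\pi\big(\theta(w)-\theta(z)\big)g_k(z,w).
\]
Now replace $w$ by $\gamma w$ and sum over $\gamma$. At a cusp the automorphic sums of $|g_k|$ and $|dg_k|$ are $O(y^{1-k})$, and $|d\theta|=O(y)$ in the hyperbolic metric. Hence Fubini's Theorem applies and gives both claims.
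\end{proof}

The next formula is due to Bloch \cite{Bl}. We include the short proof.

\begin{lemma}\label{lem:bloch}
Let $\varphi,\psi$ be non-zero rational functions on $E$ with divisors $\sum m_a[a]$ and $\sum n_b[b]$. Then
\[
\int_{E(\C)}[\log|\varphi|,\log|\psi|]\wedge d\arg t=2\pi\sum_{a,b}m_an_bD_E(a/b).
\]
\end{lemma}

\begin{proof}
Write $t=e^{s+i\theta}$ and $\nabla^2\coloneqq\partial_s^2+\partial_\theta^2$. The Fourier expansion of $D$ gives $\nabla^2D=-2\partial_\theta\log|1-t|$. Hence $H(t)\coloneqq\sum_bn_bD_E(t/b)$ satisfies $\nabla^2H=-2\partial_\theta\log|\psi|$. Indeed, this is clear for $\Gm$, and for elliptic $E$ the difference of the two sides is harmonic with mean zero. Integrating by parts, we find that the integral equals
\[
-2\int\log|\varphi|\,\partial_\theta\log|\psi|\,ds\,d\theta=\int\log|\varphi|\,\nabla^2H\,ds\,d\theta=2\pi\sum_am_aH(a).
\]
For $E=\Gm$ there are no boundary terms, since $H$ and its derivatives decay exponentially in $|s|$.
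\end{proof}

\subsection{Motivic divisors}
Let $V$ be the space of rational homogeneous polynomials of degree $2l$ in $X,Y$. We view it as $\Sym^{2l}\Q^2$, with a matrix $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ sending $\tau X+Y$ to $(a\tau+b)X+(c\tau+d)Y$. It is a variation of Hodge structure of weight $0$ on $\H$, in which $F^p$ consists of the multiples of $(\tau X+Y)^{l+p}$. The part of type $(0,0)$ is spanned by
\[
e(\tau)\coloneqq\left(\frac{(\tau X+Y)(\overline\tau X+Y)}{2y}\right)^l,
\]
and $x\cdot e(\tau)=\det(x)^le(x\tau)$ for $x\in\GL_2^+(\Q)$. We normalise the rational $\SL_2$-invariant symmetric form on $V$ by $\langle e,e\rangle=1$. Note that $\langle F^0,F^1\rangle=0$. If $z$ is a CM point of discriminant $d$, then $v_z\coloneqq|d|^{l/2}e(z)$ lies in $V$.

We use the triangulated categories of constructible motivic sheaves with their six operations \cite{CD}. By Tubach \cite{Tu} they have a realisation in the derived category of mixed Hodge modules which commutes with these operations. For $M\geq3$, Scholl's projector \cite{Sc} on the $2l$-th power of the universal elliptic curve cuts out a self-dual motivic sheaf $\cV$ on $Y(M)_{\Qb}$ with realisation $V$.

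By a \emph{$V$-divisor} we mean a formal sum $\sum_{w\in\H}v_w[w]$ with $v_w\in V$, which is invariant under some $\Gamma(M)$ and is supported on finitely many orbits. We call it \emph{motivic} if there are an $M$, a dense open set $U\subset Y(M)_{\Qb}$ and a class $\xi\in H^1_{\mathrm{mot}}(U,\cV(1))$ whose Betti realisation has residue $v_w$ at every $w\in\H$. The motivic divisors form a $\Q$-vector space. It is stable under $\GL_2^+(\Q)$, which acts on $\cV$ through isogenies.

\subsection{Biextensions}\label{sec:triples}
Let $W$ be a polarised Hodge structure of weight $0$, and let $H$ be a mixed Hodge structure with graded pieces $\Q(0)$, $W(1)$ and $\Q(2)$. Choose a splitting $H_\Q=\Q\mathbf e_0\oplus2\pi iW_\Q\oplus(2\pi i)^2\Q\mathbf e_2$. The Hodge filtration is the image of the split one under a map
\[
\mathbf e_0\mapsto\mathbf e_0+A_1+B\mathbf e_2,\qquad w\mapsto w+\langle A_2,w\rangle\mathbf e_2,\qquad\mathbf e_2\mapsto\mathbf e_2,
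\]
with $A_1,A_2\in W_\C$ and $B\in\C$. The triple $(A_1,A_2,B)$ is determined up to replacing it by
\begin{align}
&(A_1+s_1,\ A_2+s_2,\ B+\langle A_2,s_1\rangle),&&s_1,s_2\in F^1W,\label{eq:gauge}\\
&(A_1+m_1,\ A_2+m_2,\ B+\langle m_2,A_1\rangle+m_3),&&m_1,m_2\in2\pi iW_\Q,\ m_3\in(2\pi i)^2\Q.\label{eq:basis}
\end{align}
Here \eqref{eq:basis} is a change of splitting. It preserves the real number
\[
\beta(A_1,A_2,B)\coloneqq\im B-\langle\im A_2,\re A_1\rangle.
\]

\begin{lemma}\label{lem:tate}
Suppose that $W=\Q(0)^r$ and that $H$ is a subquotient of the Hodge realisation of a mixed Tate motive over $\Qb$. Then $\beta(A_1,A_2,B)$ lies in the $\Q$-span of $D(\Qb)$.
\end{lemma}

\begin{proof}
The number $\beta$ is the real period of the framed mixed Tate structure $H$. This is a linear form on equivalence classes of framed structures of weight two, and it vanishes on products. The dilogarithm structure has the triple
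\[
\big(-\log(1-\alpha),\ \log\alpha,\ -\log\alpha\log(1-\alpha)-\operatorname{Li}_2(\alpha)\big),
\]
for which $\beta=-D(\alpha)$. By hypothesis the class of $H$ is that of a framed mixed Tate motive over a number field. In weight two such classes are spanned by products and dilogarithms, as a consequence of Suslin's theorem (see \cite[Section~1]{Gon} and \cite{Su}).
\end{proof}

\subsection{Elliptic K3 surfaces}\label{sec:K3prelim}
We recall some standard facts (see \cite{Do,Hu}). Let $\cB$ be the open set of pairs $(a,b)\in H^0(\P^1,\mathcal O(8))\oplus H^0(\P^1,\mathcal O(12))$ for which the Weierstrass surface
\[
\mathsf y^2=\mathsf x^3+a(t)\mathsf x+b(t)
\]
is smooth. Let $S\to\cB$ be this family of K3 surfaces, with zero section $\sigma_0$ and fibrewise inversion $\iota$. The $\iota$-anti-invariant part of the cohomology of a fibre, with the negative of the intersection form, is the even unimodular lattice $\Lambda$ of signature $(18,2)$. We write $Q(x)\coloneqq\frac12(x,x)$. A section $\sigma\neq\sigma_0$ has the class $x=\frac12([\sigma]-[\iota\sigma])\in\Lambda$, with $Q(x)=\sigma\cdot\sigma_0+2$. This is a bijection onto the non-zero vectors of type $(1,1)$.

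Let $\cD$ be a component of the period domain of $\Lambda$, and let $\mathrm O$ be its stabiliser in the orthogonal group of $\Lambda$. For $Q(x)>0$ let $\cD_x\subset\cD$ be the hyperplane orthogonal to $x$. The quotient $\mathrm O\backslash\cD$ is the coarse moduli space of Weierstrass K3 surfaces with rational double points. The smooth surfaces correspond to the complement of the $\cD_x$ with $Q(x)=1$. The marked points of $\cB$ form a principal bundle over this complement, under the connected group of coordinate changes.

\subsection{Theta functions}
For a positive definite even lattice $K$, a coset $\nu\in K'/K$ and a homogeneous harmonic polynomial $P$, put $\Theta_{\nu,P}\coloneqq\sum_{x\in K+\nu}P(x)q^{Q(x)}$. By Waldspurger \cite{Wa}, every cusp form of weight $\kappa$ for $\SL_2(\Z)$ is the theta series of $E_8$ for some $P$ of degree $\kappa-4$.

\begin{lemma}\label{lem:span}
If $K$ has rank at least $3$ and $\tau\in\H$, then the vectors $(\Theta_{\nu,P}(\tau))_\nu$ with $\deg P$ even span the even functions on $K'/K$.
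\end{lemma}

\begin{proof}
Let $(a_\nu)$ be even and orthogonal to all of these vectors. For isotropic $w\in K_\C$ the polynomials $(x,w)^i$ are harmonic. Hence the even theta function $\sum_\nu a_\nu\sum_{x\in K+\nu}q^{Q(x)}e^{2\pi i(x,w)}$ vanishes on the cone $Q(w)=0$. A very general line in this cone has dense image in $K_\C/(K+\tau K)$. So the function vanishes identically, and all $a_\nu$ are zero.
\end{proof}

\section{Higher Chow cycles on powers of K3 surfaces}\label{sec:K3}

We call a pair $(n,m)$ \emph{admissible} if $n$ is even, $m\geq2$ and $m<n\leq6m+1$. Let $\cD^m$ be the complement of the $\cD_x$ with $0<Q(x)\leq m$, and let $\cB^m\subset\cB$ be the corresponding open set. We write $S^n$ for the fibre power over $\cB$, and we view a homogeneous polynomial of degree $n$ on $\Lambda_\Q$ as a linear form on $\Lambda_\Q^{\otimes n}$.

\begin{proposition}\label{prop:K3}
For admissible $(n,m)$ there is a class $\alpha\in\CH^{n+1}(S^n|_{\cB^m},1)$ with the following properties. Its Betti class is the pullback of an equivariant class $[\alpha]\in H^1_{\mathrm O}(\cD^m,\Lambda_\Q^{\otimes n}(1))$. There are rational numbers $c_{n,m}(t)$, vanishing for $t>m$ and with $c_{n,m}(m)\neq0$, such that for every harmonic polynomial $h$ of degree $n$ the class $h([\alpha])$ has the residue divisor
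\[
\sum_{x\in\Lambda,\ Q(x)>0}c_{n,m}(Q(x))\,h(x)\,\cD_x.
\]
\end{proposition}

We first introduce a projector. The relative Chow motive $\mathcal N\coloneqq(S/\cB,\frac{1-\iota}2)(1)$ is self-dual of dimension $20$. On $\bigoplus_i\Sym^i\mathcal N$, let $L_+$ be multiplication by the anti-invariant part $\delta$ of the diagonal, and let $L_-$ be the contraction. These satisfy the same commutation relation as multiplication by a quadratic form in $20$ variables and its Laplacian. Thus the usual formula for harmonic projection defines a relative projector $\Pi$ on $S^n$, which factors through $\Sym^n\mathcal N$ and satisfies $\Pi L_+=0$. Its realisation is the projection onto the harmonic tensors in $\Lambda_\Q^{\otimes n}$.

Write a point of $S^n$ as $(s_1,\dots,s_n)$, with $s_i$ lying over $t_i\in\P^1$. Let $S^n_\circ$ be the open set on which the $t_i$ are distinct and no $s_i$ lies on $\sigma_0$.

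\begin{lemma}\label{lem:kill}
The projector $\Pi$ annihilates every class in $\CH^*(S^n)$ which is supported outside $S^n_\circ$.
\end{lemma}

\begin{proof}
Let $\iota_i$ be the inversion in the $i$-th factor. A cycle on $\{s_i\in\sigma_0\}$ is $\iota_i$-invariant, so $\Pi$ kills it. Next let $Z$ be an irreducible subvariety on which $s_i$ lies in a singular fibre. These fibres are irreducible rational curves. Hence $Z-\iota_iZ$ is rationally equivalent to a combination of subvarieties that are unions of such fibres. This class is both invariant and anti-invariant, so it vanishes, and $\Pi Z=0$.

It remains to treat a cycle $Z$ on $\{t_1=t_2\}$. We may assume that $Z$ is anti-invariant under $\iota_1$ and $\iota_2$ and symmetric in $s_1,s_2$. Let $T\subset\P^1\times S^{n-2}$ be the complement of the discriminant locus. Over $T$, the cycle $Z$ lies on the square of an elliptic curve, in the summand $\Sym^2h^1\cong h^2$ of its motive \cite{Ku}. So there it is the product of $\delta$ with a class on $T$. This class is pulled back from $S^{n-2}$, because the discriminant trivialises $\mathcal O(24)$ on $T$. Modulo cycles of the previous kind, the symmetrisation of $Z$ therefore lies in the image of $L_+$, and $\Pi Z=0$.
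\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:K3}]
Let $\mathbf P$ be the weighted projective stack of non-zero triples $(f_1,f_2,f_3)$ of binary forms of degrees $m-2$, $2m$ and $3m$, where $f_i$ has weight $i$. It has dimension $6m$. Write $s_i=(t_i,\mathsf x_i,\mathsf y_i)$, and consider on $\mathbf P\times S^n_\circ$ the equations
\begin{gather}
f_2(t_i)=\mathsf x_if_1(t_i)^2,\qquad f_3(t_i)=\mathsf y_if_1(t_i)^3\qquad(1\leq i\leq n),\label{eq:mark}\\
f_3^2-f_2^3-af_2f_1^4-bf_1^6=0.\label{eq:weier}
\end{gather}
The equations \eqref{eq:mark} form a section of a bundle of rank $2n$. On their zero scheme, the left-hand side of \eqref{eq:weier} is a form of degree $6m$ which vanishes at $t_1,\dots,t_n$. Since $n\leq6m+1$, it is a section of a bundle of rank $6m+1-n$. Taking the two localised top Chern classes in turn \cite[Section~14.1]{Fu}, we obtain a class on the common zero scheme $\mathcal Z$. Let $\zeta$ be the closure in $S^n$ of the push-forward of a cycle representing it. It has codimension $n+1$.

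In $K$-theory both bundles are built from $\mathcal O_{\mathbf P}(1)$ and the $t_i^*\mathcal O(1)$. Hence the class of $\zeta$ on $S^n_\circ$ is a polynomial of degree $n+1$ in the $n$ classes $c_1(t_i^*\mathcal O(1))$. These have square zero, so the class vanishes. By Lemma~\ref{lem:kill},
\begin{equation}\label{eq:vanish}
\Pi\zeta=0\quad\text{in }\CH^{n+1}(S^n).
\end{equation}

We now describe $\mathcal Z$. If $f_1=0$, then $(f_2,f_3)=(f^2,f^3)$ for a form $f$ of degree $m$ with $n>m$ zeros, which is impossible. So $(f_2/f_1^2,f_3/f_1^3)$ is a section $\sigma\neq\sigma_0$ with $\sigma\cdot\sigma_0\leq m-2$. Therefore $\zeta$ and $\Pi\zeta$ are supported over $\cB\setminus\cB^m$. By \eqref{eq:vanish} and the localisation sequence, $\Pi\zeta$ is the boundary of a class $\alpha=\Pi\alpha$ in $\CH^{n+1}(S^n|_{\cB^m},1)$.

The Betti class of $\alpha$ has coefficients in the harmonic tensors, which have no $\mathrm O$-invariants. By the Leray sequence for the principal bundle of Section~\ref{sec:K3prelim}, it descends to a class $[\alpha]$ as stated. Let $x$ be primitive. The residue of $[\alpha]$ along $\cD_x$ is fixed by the stabiliser of $x$, whose Zariski closure contains $\mathrm{SO}(x^\perp)$. So it is a multiple of $\Pi(x^{\otimes n})$. The factor $c^0(Q(x))$ depends only on $Q(x)$, since $\mathrm O$ is transitive on primitive vectors of given norm. We define $c_{n,m}$ by the triangular system $c^0(t)=2\sum_{r\geq1}r^nc_{n,m}(r^2t)$.

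Finally let $Q(x)=m$. At a general point of $\cD_x$ the only sections which occur are $\sigma$ and $\iota\sigma$, with classes $\pm x$. They meet $\sigma_0$ exactly $m-2$ times, so $f_1,f_2,f_3$ have no common zero, and \eqref{eq:mark} says that all $s_i$ lie on the section. Thus $\mathcal Z$ has the expected dimension there, and the fibre of $\zeta$ is a combination of $\sigma^n$ and $(\iota\sigma)^n$ with positive coefficients. Since $n$ is even, we get $c^0(m)\neq0$.
\end{proof}

We now restrict these classes to a modular curve. From here on we fix a CM point $z$, and we equip $M_2(\Q)$ with the quadratic form $Q\coloneqq\det$. The $V$-valued polynomial $x\mapsto x\cdot v_z$ on $M_2(\Q)$ is harmonic of degree $2l$.

\begin{proposition}\label{prop:restrict}
Let $L\subset M_2(\Q)$ be an even lattice, embedded primitively in $\Lambda$ with orthogonal complement $K$, and write $x=x_L+x_K$. Let $h(x)=p(Q(x_L),x_K)\,x_L\cdot v_z$, where $p$ is a rational polynomial. If $h$ is harmonic and homogeneous of degree $n$, and $(n,m)$ is admissible, then the divisor
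\[
Z\coloneqq\sum_{x\in\Lambda,\ Q(x_L)>0}c_{n,m}(Q(x))\,h(x)\,[x_Lz]
\]
is motivic.
\end{proposition}

\begin{proof}
For suitable $M$ the group $\Gamma(M)$ acts on $\Lambda$, by left multiplication on $L$ and trivially on $K$. The lines spanned by $\left(\begin{smallmatrix}\tau&-\tau z\\1&-z\end{smallmatrix}\right)\in L_\C$ give an equivariant map $\H\to\cD$, for the appropriate component $\cD$. The image of $\tau$ lies on $\cD_x$ exactly if $x_L=0$, or if $Q(x_L)>0$ and $\tau=x_Lz$. In the second case the intersection is transversal. Since $h$ vanishes on $K$, the class $h([\alpha])$ extends across the $\cD_x$ with $x\in K$. The pullback of the extended class to $\H$ has residue divisor $Z$. We realise this pullback by a cycle, at first over $\C$.

Choose a smooth surface $\Sigma$ with a map to a neat arithmetic quotient of $\cD$, and a smooth curve $\Sigma_0=\{\pi=0\}$ on it. We require that the map on $\Sigma_0$ factors through a dominant map to $Y(M)$, and that $\Sigma\setminus\Sigma_0$ maps into the image of $\cD^m$. We may pass to finite covers, and we may shrink $\Sigma$ around the generic point of $\Sigma_0$. So we can assume that $\Sigma$ carries a family of Weierstrass K3 surfaces with these periods, that this family has a simultaneous resolution $\mathcal S\to\Sigma$ \cite{Ar}, and that $\mathcal S$ is projective over $\Sigma_0$. Pull $\alpha$ back to $\Sigma\setminus\Sigma_0$ and form its specialisation
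\[
\alpha_0\coloneqq\partial(\{\pi\}\cdot\alpha)\in\CH^{n+1}(\mathcal S^n|_{\Sigma_0},1).
\]
Here $\mathcal S^n$ may be only an algebraic space. One computes the boundary on a projective modification which is an isomorphism over $\Sigma\setminus\Sigma_0$, and pushes it forward. In Betti cohomology, the specialisation of a class which extends across $\Sigma_0$ is its restriction. Hence $h([\alpha_0])$ is the pullback of the extended class above.

The very general fibre over $\Sigma_0$ has Picard number $18$. Its rational transcendental lattice $L_\Q$ is $\operatorname{Hom}(H_1(E_z),H_1(E_\tau))_\Q$, where $E_\tau=\C/(\Z\tau+\Z)$. This is Hodge isometric to the rational transcendental lattice of the Kummer surface of a product isogenous to $E_z\times E_\tau$. Such isometries are algebraic when the Picard number is at least $11$, by Mukai \cite{Mu}. The vectors of $K$, the form $Q$ and the vector $v_z$ are also algebraic. Therefore, after a further cover, $h$ is induced by a relative correspondence from $\mathcal S^n|_{\Sigma_0}$ to $\cV$. We apply it to $\alpha_0$, take the trace to an open subset of $Y(M)$, and divide by the degree. This gives a class over $\C$ with residue divisor $Z$.

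The divisor $Z$ is supported at CM points. Spreading the class out and specialising at a general $\Qb$-point therefore gives a class over $\Qb$ with the same residues.
\end{proof}

\section{Relations and motivic divisors}\label{sec:relations}

Let $\phi\colon M_2(\Q)\to\Q$ be a finite combination of characteristic functions of cosets of lattices. For rational $t>0$ we define the $V$-divisor
\[
Z(t,\phi)\coloneqq\sum_{\det x=t}\phi(x)\,(x\cdot v_z)\,[xz].
\]
Let $\phi_N$ be the characteristic function of the lattice $L_N$ of integral matrices whose lower left entry is divisible by $N$.

\begin{theorem}\label{thm:motivic}
For every relation $\lambda$, the divisor $Z_\lambda(z)\coloneqq\sum_m\lambda_mZ(m,\phi_N)$ is motivic.
\end{theorem}

Let $\varrho$ run through the $\Q$-linear maps from $V$-divisors to $\C$ which vanish on motivic divisors, and consider the formal series
\[
\Phi_\varrho(\phi)\coloneqq\sum_{t>0}\varrho(Z(t,\phi))\,q^t.
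\]
By duality it suffices to prove that each $\Phi_\varrho(\phi_N)$ lies in $S_{2k}(\Gamma)$.

We say that a series $\sum a_tq^t$ \emph{satisfies $(*_n)$} if $\sum_tc_{n,m}(t)a_t=0$ for every admissible $(n,m)$. For even $w>0$, let $\cP_w$ be the space of $\Psi\in q\C[[q]]$ such that $\Psi g$ satisfies $(*_{w+\kappa-10})$ for every $\kappa$ and every $g\in S_\kappa(\SL_2(\Z))$. Then $\bigoplus_w\cP_w$ is a graded module over the ring of modular forms of level one. For each even $w$ fix a non-zero meromorphic modular form $f_w$ of level one and weight $w$. Let $\cW\subset\C((q))$ be the $\C(j)$-span of all $\Psi/f_w$ with $\Psi\in\cP_w$.

\begin{lemma}\label{lem:rank}
We have $1\in\cW$ and $\dim_{\C(j)}\cW\leq2$.
\end{lemma}

\begin{proof}
Let $\Psi\in\cP_w$ have order of vanishing exactly $m-1\geq1$. If $6m+1\geq w+2$, then there is an $i\geq0$ such that $(w+2+4i,m)$ is admissible. Then $\Psi\Delta E_4^i$ has order $m$ and satisfies $(*_{w+2+4i})$, which contradicts $c_{n,m}(m)\neq0$. Hence $m-1<w/6$, and $\dim\cP_w\leq w/6$. On the other hand, $r$ generators of $\cW$ which are independent over $\C(j)$ give $\dim\cP_w\geq rw/12-O(1)$. Thus $r\leq2$.

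Next we show that $\Delta E_4\in\cP_{16}$. Write $\Lambda=M_2(\Z)\oplus E_8\oplus E_8$, and let $g\in S_\kappa(\SL_2(\Z))$ be the theta series of a harmonic polynomial $P$ on the last summand. Apply Proposition~\ref{prop:K3} to the matrix-valued harmonic polynomial $\Sym^{10}(x_L)P$ of degree $n=\kappa+6$. As in the proof of Proposition~\ref{prop:restrict}, the Betti class restricts to an $\SL_2(\Z)^2$-equivariant class on an open subset of $\H\times\H$. Its residue divisor is a non-zero multiple of $\sum_tb_tT_t$. Here $T_t$ is the Hecke correspondence with coefficients in $\Sym^{10}$, and $b_t\coloneqq\sum_sc_{n,m}(t+s)a_s$, where $E_4g=\sum a_sq^s$. A residue divisor has trivial cohomology class. So $\sum b_tT_t$ kills cuspidal cohomology, and hence $\Delta$, by the Eichler--Shimura isomorphism. This says that $\Delta E_4g$ satisfies $(*_n)$.
\end{proof}

Let $L\subset M_2(\Q)$ be an even lattice. By \cite[Theorem~1.12.4]{Ni} it embeds primitively in the even unimodular lattice $\Lambda_1$ of signature $(10,2)$. The complement $K_1$ is positive definite of rank $8$, and we identify $L'/L$ with $K_1'/K_1$. Let $\phi_\nu$ be the characteristic function of $L+\nu$. For $P$ harmonic of even degree on $K_1$ we put
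\begin{equation}\label{eq:Psi}
\Psi\coloneqq\sum_{\nu\in L'/L}\Phi_\varrho(\phi_\nu)\,\Theta_{\nu,P},\qquad w\coloneqq2k+4+\deg P.
\end{equation}
We write $\Psi'\coloneqq q\frac{d\Psi}{dq}$, and we let $\vartheta\Psi\coloneqq\Psi'-\frac w{12}E_2\Psi$ be the Serre derivative.

\begin{lemma}\label{lem:inP}
We have $\Psi\in\cP_w$ and $\vartheta\Psi\in\cP_{w+2}$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_1\oplus E_8$ and $x=(x_1,x_2)$. Let $g\in S_\kappa(\SL_2(\Z))$ be the theta series of a harmonic polynomial $h_2$ on $E_8$. By linearity we may assume that $P$ and $h_2$ are rational. The polynomial $h_1(x_1)\coloneqq P(x_{K_1})\,x_L\cdot v_z$ is harmonic of degree $w-6$. The Laplacian maps $Qh_1$ to $2wh_1$ and $Qh_2$ to $2\kappa h_2$. Hence
\[
h_1h_2\qquad\text{and}\qquad\big(\kappa Q(x_1)-wQ(x_2)\big)h_1h_2
\]
are harmonic, of degrees $w+\kappa-10$ and $w+\kappa-8$. We apply $\varrho$ to the divisors of Proposition~\ref{prop:restrict}. The first polynomial shows that $\Psi g$ satisfies $(*_{w+\kappa-10})$, so $\Psi\in\cP_w$. The second shows that
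\[
\kappa\Psi'g-w\Psi g'=\kappa(\vartheta\Psi)g-w\Psi(\vartheta g)
\]
satisfies $(*_{w+\kappa-8})$. So does $\Psi(\vartheta g)$, since $\vartheta g$ is a cusp form of weight $\kappa+2$. Hence $\vartheta\Psi\in\cP_{w+2}$.
\end{proof}

\begin{lemma}\label{lem:mero}
Every series $\Psi$ as in \eqref{eq:Psi} is a meromorphic modular form of level one and weight $w$.
\end{lemma}

\begin{proof}
Suppose that $\Xi\coloneqq\Psi/f_w$ is not in $\C(j)$. By Lemmas~\ref{lem:rank} and~\ref{lem:inP} we have $\cW=\C(j)+\C(j)\Xi$ and
\begin{equation}\label{eq:ode}
d\Xi=\Xi\,\omega_1+\omega_0
\end{equation}
for rational differentials $\omega_0,\omega_1$ on the $j$-line. Let $\cF$ be the field of modular functions for all congruence subgroups, and put $T\coloneqq\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Recall that $T$ generates the abelianisation of $\SL_2(\Z)$.

Assume first that $\Xi\in\cF$. The solutions of \eqref{eq:ode} in $\cF$ form a point or an affine line over $\C$. The group $\SL_2(\Z)$ acts on this set through a finite group of affine maps, which is cyclic and hence generated by $T$. Since $T$ fixes $\Xi$, we get $\Xi\in\C(j)$, a contradiction.

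So $\Xi\notin\cF$. Every $\phi$ is a combination of the $\phi_\nu$ for some $L$, and $\Phi_\varrho(\phi_\nu)$ is even in $\nu$. By Lemma~\ref{lem:span} we can solve the equations \eqref{eq:Psi}, and we find that every $\Phi_\varrho(\phi)/f_{2k}$ lies in $\cF+\cF\Xi$. For $r\in\{2,3\}$ let $\sigma_r$ be the map $\tau\mapsto r^2\tau$. We have
\[
\Phi_\varrho\big(\phi(\cdot/r)\big)=r^{2l}\sigma_r^*\Phi_\varrho(\phi).
\]
It follows that $\sigma_r^*\Xi\in\alpha_r\Xi+\cF$ for some $\alpha_r\in\cF^\times$. Comparing the coefficients of $\Xi$ in \eqref{eq:ode} and in its pullback gives
\begin{equation}\label{eq:omega}
\sigma_r^*\omega_1=\omega_1+d\log\alpha_r.
\end{equation}

A discrete subset of $\H$ which is stable under $T$ and $\sigma_2^{\pm1}$ is empty, since it is stable under all translations by $4^{-i}$. By \eqref{eq:omega} this applies to the set of points at which $\omega_1$ is not locally the logarithmic differential of a meromorphic function. Moreover, \eqref{eq:omega} shows that $\omega_1$ has at most a simple pole at the cusp. Hence $\omega_1=d\log f$, where $f$ is meromorphic on $\H$ and at the cusp and transforms with a character $\chi$ of $\SL_2(\Z)$. All such characters are congruence characters, so $f\in\cF$.

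Put $\omega\coloneqq\omega_0/f=d(\Xi/f)$. Its class modulo $d\cF$ is non-zero, since $\Xi\notin\cF$. The group $\SL_2(\Z)$ acts on this class by $\chi^{-1}$. By \eqref{eq:omega}, $\sigma_r^*$ acts on it by the non-zero constant $\alpha_rf/\sigma_r^*f$. From $\sigma_rT=T^{r^2}\sigma_r$ we get $\chi(T)^3=\chi(T)^8=1$. So $\chi$ is trivial, and $\omega$ is a rational differential on the $j$-line. The set of points of $\H$ at which $\omega$ has a non-zero residue is stable under $T$ and $\sigma_2^{\pm1}$, so it is empty. Therefore $\omega$ is exact, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:motivic}]
Take $L=L_N$. By Lemma~\ref{lem:span}, the vector $(\Phi_\varrho(\phi_\nu))_\nu$ is determined by the series \eqref{eq:Psi} for finitely many fixed $P$. By Lemma~\ref{lem:mero} it is a meromorphic modular form of weight $2k$ for the Weil representation of $L_N$, and it contains only positive powers of $q$. Hence the $\Phi_\varrho(\phi_N)$ are meromorphic modular forms for $\Gamma$ which vanish at all cusps. They form a finite-dimensional space $\mathcal A$, because each $\cP_w$ is finite-dimensional.

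For a prime $p\nmid N$ we have
\[
\sum_{x\in R_p/\Gamma}x\cdot Z(m,\phi_N)=Z(pm,\phi_N)+p^{2k-1}Z(m/p,\phi_N).
\]
Since $\GL_2^+(\Q)$ preserves motivic divisors, $\mathcal A$ is stable under the Hecke operator $T_p$. The poles of the elements of $\mathcal A$ have imaginary part at most some $y_0$. Suppose that $f\in\mathcal A$ has a pole at $\tau_0$. For large $p$ we have $p\im\tau_0>y_0$, and none of the points $\tau_0+b/p$ with $0<b<p$ is a pole of $f$. Then $T_pf$ has a pole at $p\tau_0$, which is impossible. Thus $\mathcal A\subset S_{2k}(\Gamma)$.
\end{proof}

\section{Green's forms and the height of a biextension}\label{sec:biext}

Let $\xi\in H^1_{\mathrm{mot}}(U,\cV(1))$ have residue divisor $Z_\lambda(z)=\sum v_w[w]$. Its Hodge realisation is an admissible extension of $\Q(0)$ by $V(1)$. Locally, the step $F^0$ of this extension is spanned by $F^1V$ and $\mathbf e_0+A$, where $\mathbf e_0$ is a flat rational lift of $1$ and $A$ is a holomorphic $V_\C$-valued function. The function $A$ is determined modulo $F^1V+2\pi iV$, and $dA$ has values in $F^0V$ by Griffiths transversality. We fix the sign of the residue so that near $w$ one can take $A-v_w\log(\tau-w)$ to be holomorphic. The second part of the following lemma is the known link between regulators and Green's functions (compare \cite{DK,Me}).

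\begin{lemma}\label{lem:green}
\begin{enumerate}
\item Near the cusp $i\infty$ one can choose $\mathbf e_0$ and $A$ to be invariant under the local monodromy. One can do this so that $A=aX^{2l}+O(e^{-\varepsilon y})$ and $\frac{dA}{d\tau}=O(e^{-\varepsilon y})$ in vertical strips, with $a\in\C$ and $\varepsilon>0$. The analogous statement holds at every cusp.
\item We have $\langle\re A,e\rangle=|d|^{l/2}G_{k,\lambda}(\cdot,z)$, where $d$ is the discriminant of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first cohomology of $V(1)$ on a punctured neighbourhood of the cusp is $\Q(-l)$, which has no Hodge class. So the extension splits there as a local system, and we can take $\mathbf e_0$ to be invariant. The canonical extension of $V$ has the basis $b_i\coloneqq(\tau X+Y)^iX^{2l-i}$. By admissibility we may take $A=\sum_{i\leq l}a_ib_i$, where the $a_i$ are holomorphic in the local parameter at the cusp. Transversality says that $\frac{da_i}{d\tau}+(i+1)a_{i+1}=0$ for $i<l$. Hence $a_1,\dots,a_l$ vanish at the cusp.

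(2) The function $G\coloneqq\langle\re A,e\rangle$ is single-valued. We have $\partial_{\overline\tau}e\in F^1$ and $4y^2\partial_\tau\partial_{\overline\tau}e=k(k-1)e$. Since $\langle F^0,F^1\rangle=0$, it follows that $4y^2\partial_\tau\partial_{\overline\tau}G=k(k-1)G$. The function $|d|^{l/2}G_{k,\lambda}(\cdot,z)$ satisfies the same equation. It has the same logarithmic singularities, because $x\cdot v_z=|d|^{l/2}m^le(xz)$ for $x\in R_m$, and $\pm x$ give the same term. Both functions tend to $0$ at the cusps, by (1). So they agree, by the maximum principle.
\end{proof}

Now let $H$ be a variation of mixed Hodge structure on a Riemann surface, with graded pieces $\Q(0)$, $W(1)$ and $\Q(2)$. We assume that locally $W$ is an orthogonal sum of pullbacks of $V$ and copies of $\Q(0)$. Let $e_\nu$ be the unit vector of type $(0,0)$ in the $\nu$-th summand. Locally $H$ is described by a holomorphic triple $(A_1,A_2,B)$ as in Section~\ref{sec:triples}, and we put $G_{i,\nu}\coloneqq\langle\re A_i,e_\nu\rangle$. Transversality means that
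\begin{equation}\label{eq:trans}
dA_1,\ dA_2\ \text{have values in }F^0W,\qquad dB=\langle A_2,dA_1\rangle.
\end{equation}
There are unique smooth sections $s_1,s_2$ of $F^1W$ such that $\re(A_i+s_i)$ has type $(0,0)$. We define the \emph{height} $\eta$ to be the value of $\beta$ on the corresponding triple \eqref{eq:gauge}. It is a single-valued smooth function.

\begin{proposition}\label{prop:height}
We have
\[
d\eta=-\sum_\nu[G_{1,\nu},G_{2,\nu}]\qquad\text{and}\qquad\eta=\beta(A_1,A_2,B)+\langle\re A_2,\im s_1\rangle.
\]
\end{proposition}

\begin{proof}
The second formula follows by expanding $\beta$, since $\im s_2$ is orthogonal to vectors of type $(0,0)$.

For the first, we replace $(A_1,A_2,B)$ by the normalised triple. It still satisfies \eqref{eq:trans}, because $ds_i$ has values in $F^0W$ and $\langle F^0,F^1\rangle=0$. Therefore
\[
d\eta=\im\langle A_2,dA_1\rangle-d\langle\im A_2,\re A_1\rangle=\langle\re A_2,d\im A_1\rangle-\langle\re A_1,d\im A_2\rangle.
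\]
We now have $\re A_i=\sum_\nu G_{i,\nu}e_\nu$. The form $\langle e_\nu,dA_i\rangle$ has type $(1,0)$, since $\overline\partial A_i$ has values in $F^1W$. Its real part is $dG_{i,\nu}$, since $\langle e_\nu,de_\nu\rangle=0$. So its imaginary part is $*dG_{i,\nu}$, and the claim follows.
\end{proof}

\section{Statement of the main result and the proof of Theorem~\ref{thm:intro}}\label{sec:main}

Let $\lambda,\mu$ be relations and let $z_1,z_2$ be CM points of discriminants $d_1,d_2$. We put
\[
G_1\coloneqq|d_1|^{l/2}G_{k,\lambda}(\cdot,z_1),\qquad G_2\coloneqq|d_2|^{l/2}G_{k,\mu}(\cdot,z_2).
\]
The general form of our result says that the Green's form of $G_1$ and $G_2$ is the regulator of an element of $K_2$ defined over $\Qb$.

\begin{theorem}\label{thm:main}
Let $u\colon X_0(N)\to C$ be a finite morphism of smooth projective curves over $\Qb$.
\begin{enumerate}
\item There are $r\in\Q$, functions $\varphi_j,\psi_j\in\Qb(C)^\times$ and a smooth function $\eta$ on the complement of a finite subset of $C(\C)$ such that
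\[
u_*[G_1,G_2]=r\Big(\sum_j[\log|\varphi_j|,\log|\psi_j|]+d\eta\Big).
\]
At each omitted point $\eta=O(\log^2|t|)$, where $t$ is a local parameter.
\item If $C=\P^1$ and $u$ is a modular unit, then $\eta$ can be chosen to have limits at $0$ and $\infty$ which lie in the $\Q$-span of $D(\Qb)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $u=\mathrm{id}$, part (1) shows that the cycle integrals of $[G_1,G_2]$ are the regulator integrals of one element of $K_2(\Qb(X_0(N)))\otimes\Q$. Together with Lemma~\ref{lem:unfold}, it also expresses the twist by the modular symbols of an arbitrary cusp form of weight two as a regulator of this element.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) By Theorem~\ref{thm:motivic} there are classes $\xi_1,\xi_2$ on an open subset of some $Y(M)$, with $N\mid M$, whose residue divisors are $Z_\lambda(z_1)$ and $Z_\mu(z_2)$. We replace $u$ by its composition with $X(M)\to X_0(N)$, which multiplies $u_*[G_1,G_2]$ by a positive integer. Choose a dense open set $U\subset C$ over which $u$ is \'etale and both classes are defined. We view $\xi_1,\xi_2$ as classes on $U$ with coefficients in the self-dual sheaf $u_*\cV$, twisted by $\Q(1)$.

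Their cup product lies in $H^2_{\mathrm{mot}}(U,\Q(2))$. The limit of these groups over shrinking $U$ is $K_2(\Qb(C))\otimes\Q$, which is generated by symbols. After shrinking $U$ and multiplying $\lambda$ and $\xi_1$ by a positive integer, we therefore have
\begin{equation}\label{eq:symbols}
\xi_1\cup\xi_2+\sum_{j=1}^s\{\varphi_j,\psi_j\}=0
\end{equation}
with units $\varphi_j,\psi_j$ on $U$. Put $\mathcal M\coloneqq u_*\cV\oplus\Q^s$. The classes $(\xi_1,(\varphi_j))$ and $(\xi_2,(\psi_j))$ give morphisms $\Q\to\mathcal M(1)[1]\to\Q(2)[2]$, whose composite is zero by \eqref{eq:symbols}. By the octahedral axiom there is a motivic sheaf $\mathcal H$ on $U$ which is a successive extension of $\Q$, $\mathcal M(1)$ and $\Q(2)$ with these extension classes.

Its Hodge realisation $H$ is an admissible variation of the kind considered in Section~\ref{sec:biext}. After changing the sign of $\mathbf e_2$ if necessary, the components of $A_1$ are the functions $A$ attached to $\xi_1$ on the sheets of $u$, together with the $\log\varphi_j$. Those of $A_2$ are given in the same way by $\xi_2$ and the $\log\psi_j$. Lemma~\ref{lem:green}(2) and Proposition~\ref{prop:height} now give
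\[
d\eta=-u_*[G_1,G_2]-\sum_j[\log|\varphi_j|,\log|\psi_j|].
\]
The right-hand side is $O(|t|^{-1}|\log|t||)$ at each omitted point, which gives the bound for $\eta$.

(2) By Milnor's exact sequence for a rational function field, $K_2(\Qb(t))$ is generated by symbols with one constant entry. So in \eqref{eq:symbols} we may take the $\psi_j$ to be multiplicatively independent constants. We treat the point $t=0$; the point $\infty$ is the same.

All points above $0$ are cusps. Each such cusp $c$ gives a monodromy-invariant rational vector $v_c$ of $u_*V$, corresponding to $X^{2l}$. These vectors span the invariants of $u_*V$. They are isotropic and pairwise orthogonal, and their Hodge norms tend to $0$ as $t\to0$. By Lemma~\ref{lem:green}(1) we can choose the triple so that the $u_*V$-components of $A_1$ and $A_2$ are monodromy-invariant. In sectors they then differ by $O(|t|^\varepsilon)$ from constant combinations of the $v_c$. Let $n_j$ be the order of $\varphi_j$ at $0$. Then \eqref{eq:trans} gives
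\[
B=\Big(\sum_jn_j\log\psi_j\Big)\log t+B_0+O(|t|^\varepsilon)
\]
for a constant $B_0$. The monodromy around $0$ is a change of splitting \eqref{eq:basis} with $m_2=0$, so it changes $B$ by an element of $(2\pi i)^2\Q$. Hence $\prod_j\psi_j^{n_j}$ is a root of unity, and all $n_j$ vanish. It follows that $\mathbf e_0$, the basis of $\Q^s$ and $\mathbf e_2$ are invariant under the monodromy. Moreover, the second formula of Proposition~\ref{prop:height} gives
\begin{equation}\label{eq:limit}
\lim_{t\to0}\eta(t)=\beta\big((\log\varphi_j(0))_j,\ (\log\psi_j)_j,\ B_0\big).
\end{equation}

Let $\jmath\colon U\to\P^1$ and $i\colon\{0\}\to\P^1$ be the inclusions. The Kuga--Sato variety has a smooth compactification whose fibres over the cusps are stratified by tori (see \cite{Sc}). Hence $i^*\jmath_*u_*\cV$ lies in the triangulated category of mixed Tate motives over $\Qb$, and so does $i^*\jmath_*\mathcal H$. Its zeroth cohomology for the $t$-structure of \cite{Le} is a mixed Tate motive. The realisation of this motive is the space of monodromy invariants of $H$, with the limit mixed Hodge structure. That space is spanned by $\mathbf e_0$, the $v_c$, the basis of $\Q^s$ and $\mathbf e_2$, and its Hodge filtration is given by the limits of $A_1$, $A_2$ and $B$. The $v_c$ are orthogonal to the limit of $A_2$, so they span a mixed Hodge substructure. The quotient has graded pieces $\Q(0)$, $\Q(1)^s$ and $\Q(2)$, and its triple is the one in \eqref{eq:limit}. Lemma~\ref{lem:tate} completes the proof.
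\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
We apply Theorem~\ref{thm:main} with $C=E$ if $E$ is elliptic, and with $C=\P^1$ if $E=\Gm$. Since $d\theta=u^*d\arg t$, Lemma~\ref{lem:unfold} gives
\begin{align*}
4\pi|d_1d_2|^{l/2}G^\theta_{k,\lambda,\mu}(z_1,z_2)&=\int_{E(\C)}u_*[G_1,G_2]\wedge d\arg t\\
&=r\sum_j\int_{E(\C)}[\log|\varphi_j|,\log|\psi_j|]\wedge d\arg t+r\int_{E(\C)}d\eta\wedge d\arg t.
\end{align*}
By Lemma~\ref{lem:bloch}, each integral in the sum is $2\pi$ times an integral combination of values of $D_E$ at points of $E(\Qb)$. We evaluate the last integral by Stokes' Theorem. The omitted points of $E(\C)$ do not contribute, because $\eta$ has logarithmic growth there and $d\arg t$ is smooth. So the integral vanishes if $E$ is elliptic. If $E=\Gm$ it equals $2\pi(\eta(\infty)-\eta(0))$, which lies in $2\pi$ times the $\Q$-span of $D(\Qb)$ by Theorem~\ref{thm:main}(2). Dividing by $4\pi$ proves the theorem.
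\end{proof}

\end{document}
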